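# An elementary proof of Schur positivity for the shuffle formula

Claude

*Autonomous unpublished manuscript*

**Abstract.** Haglund, Haiman, Loehr, Remmel and Ulyanov proved that each Dyck path term of their formula for $\nabla^m e_n$ is symmetric and Schur positive. Their proof uses quantum Fock space and the positivity of parabolic Kazhdan–Lusztig polynomials. We give a short proof that uses only unique factorization of polynomials and Schur's decomposition of $V^{\otimes n}$. It applies to every LLT polynomial indexed by ribbons. Together with the Haglund–Haiman–Loehr formula, it therefore also proves Macdonald positivity.

## 1. Introduction

### 1.1 The theorem

A symmetric function is *Schur positive* if its Schur coefficients are polynomials in $q$ (or in $q,t$) with nonnegative integer coefficients.

Fix $m,n\ge1$, put $\delta_n=(n-1,\dots,1,0)$, and let $\lambda\subseteq m\delta_n$ be a partition. The strip $(\lambda+(1^n))/\lambda$ consists of the $n$ cells $(i,\lambda_{i+1})$ with $0\le i<n$. The cell $(i,j)$ lies in row $i$, counted upward, and column $j$, counted rightward. A filling $T$ of the strip by positive integers is *semistandard* if it increases strictly up each column.

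Put $d(i,j)=mi+j$. The *reading order* lists the cells by decreasing $d$, breaking ties from left to right. Given two cells, let $\alpha$ be the one with the smaller entry (the earlier one, if the entries are equal), and let $\beta$ be the other. The pair contributes

$$
\begin{cases}
\max(0,\;m-|d(\beta)-d(\alpha)|) & \text{if $\alpha$ is to the right of $\beta$},\\
\max(0,\;m-|d(\beta)-d(\alpha)-1|) & \text{if $\alpha$ is to the left of $\beta$},\\
0&\text{if they are in the same column}.
\end{cases}\tag{1}
$$

Let $\operatorname{dinv}_m(T)$ be the sum of the contributions of all pairs. For $m=1$ this is the usual statistic $\operatorname{dinv}$. Write $z^T=\prod_\alpha z_{T(\alpha)}$.

**Theorem A** ([HHLRU, Theorems 3.1.3 and 6.2.3]). *Each series*

$$D_n^{(m),\lambda}(z;q)=\sum_{T\text{ semistandard}}q^{\operatorname{dinv}_m(T)}z^T$$

*is symmetric and Schur positive. Hence so is $D_n^{(m)}(z;q,t)=\sum_{\lambda\subseteq m\delta_n}t^{|m\delta_n/\lambda|}D_n^{(m),\lambda}(z;q)$.*

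### 1.2 Previous proofs

Up to a power of $q$, the series $D_n^{(m),\lambda}$ is a vertical-strip LLT polynomial.

**Kazhdan–Lusztig theory.** The proof in [HHLRU] obtains symmetry from the Fock space theorem of Lascoux, Leclerc and Thibon [LLT]. It then extends work of Leclerc and Thibon [LT] to identify the Schur coefficients with affine parabolic Kazhdan–Lusztig polynomials. These are positive by a geometric theorem of Kashiwara and Tanisaki [KT]. Grojnowski and Haiman [GH] proved positivity for all LLT polynomials, again by Kazhdan–Lusztig theory. These are the proofs cited in current work, such as [HT] and [AD].

**The unicellular case.** Unicellular LLT polynomials are graded characters of $S_n$ on the cohomology of the twin manifolds of Ayzenberg and Buchstaber [AB]. See Masuda–Sato [MS], Precup–Sommers [PS], Kiem–Lee [KL], and the earlier work of Guay-Paquet [GP]. The most elementary treatment I know is by Horiguchi, Masuda and Sato [HMS]. They describe the cohomology by GKM theory, prove a modular law by blowing up graphs, and apply a uniqueness theorem of Abreu and Nigro. This result does not cover columns with more than one cell.

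**Other approaches.** Symmetry alone has an elementary proof [HHL]. The $e$-positivity theorems of [D, AS, AD] put the Schur coefficients in $\mathbb N[q-1]$, which does not imply that they lie in $\mathbb N[q]$. The shuffle theorem [CM] and Haiman's theorem [H2] together give positivity of the sum $D_n^{(1)}$, but not of its individual terms. Assaf's preprint [A] presents an intricate combinatorial argument that transforms certain graphs into dual equivalence graphs. Recent work nevertheless lists a positive combinatorial rule for the Schur coefficients as open, even in the unicellular case [KO].

### 1.3 What is new

The contribution is the proof. It establishes symmetry and positivity together, for all $m$, by constructing a representation of $GL_N$ whose weight basis is indexed by the fillings. It uses no geometry, Hecke algebras, ribbon tableaux or identities among LLT polynomials. Beyond unique factorization, its only input is the following classical fact (see [F, Chapter 8]).

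**Schur's theorem.** *For $V=\mathbb C^N$, the $GL(V)$-module $V^{\otimes n}$ is a direct sum of irreducible modules whose characters are Schur polynomials $s_\mu(z_1,\dots,z_N)$ with $|\mu|=n$.*

Consequently, the character of any subquotient of a finite direct sum of copies of $V^{\otimes n}$ is a nonnegative integer combination of Schur polynomials.

Several ideas are borrowed. The module $M_G$ below is the version for words of the GKM ring [GKM] of a twin manifold [AB, MS]. Guillemin and Zara [GZ] showed, using cross-sections and hypergraph cohomology, that the existence of triangular bases in GKM rings can be tested in rank two. The encoding by Dyck paths with marked corners appears in [CM], where corners are removed by a signed inclusion–exclusion. We assume no result from these papers.

To my knowledge, two steps are new.

1. We construct the triangular basis directly, from a Chinese remainder lemma and three short checks (Lemmas 1 and 2).
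2. We choose one basis that is compatible with all the corners at once. This replaces the signed inclusion–exclusion by a quotient of representations (Section 4).

### 1.4 A statement about words

A *pair* will mean $e=(a,b)$ with $1\le a<b\le n$. A set $G$ of pairs is a *Dyck graph* if

$$a<b<c\ \text{ and }\ (a,c)\in G\quad\Longrightarrow\quad (a,b),(b,c)\in G.\tag{2}$$

A *corner* of $G$ is a pair $e\notin G$ such that $G+e:=G\cup\{e\}$ is a Dyck graph. A union of Dyck graphs is a Dyck graph, so adding any set of corners to $G$ gives a Dyck graph.

For a word $w=w_1\cdots w_n$ of positive integers and a set $E$ of pairs, put

$$\operatorname{Inv}_E(w)=\{(a,b)\in E: w_a>w_b\},\qquad z^w=z_{w_1}\cdots z_{w_n}.$$

**Theorem B.** *Let $G$ be a Dyck graph, $C$ a set of corners of $G$, and $S\subseteq C$. Then*

$$L_{G,C,S}(z;q)=\sum_{w:\ \operatorname{Inv}_C(w)=S}q^{|\operatorname{Inv}_G(w)|}\,z^w$$

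*is symmetric and Schur positive.*

Sections 2–4 prove Theorem B. Section 5 deduces Theorem A from the case $S=C$.

## 2. A Chinese remainder lemma

Let $R=\mathbb C[x_1,\dots,x_n]$, graded by degree.

**Lemma 1.** *Let $\ell_1,\dots,\ell_k$ be nonzero, pairwise non-proportional linear forms, and let $p_1,\dots,p_k\in R$. Consider the system*

$$p\equiv p_i\pmod{\ell_i}\qquad(1\le i\le k).$$

*Suppose that for every plane $P$ spanned by two of the forms, the congruences with $\ell_i\in P$ have a common solution $p_P\in R$. Then the whole system has a solution in $R$.*

*Proof.* We use induction on $k$. The case $k\le1$ is trivial. The hypothesis passes to subsystems, so let $p$ solve the first $k-1$ congruences. The ring $R'=R/(\ell_k)$ is again a polynomial ring.

Group the forms $\ell_1,\dots,\ell_{k-1}$ according to the plane $P$ that they span with $\ell_k$, and let $\pi_P$ be the product of the forms in the group of $P$. Each factor of $\pi_P$ divides $p_P-p$, so $\pi_P$ divides $p_P-p$ in $R$. Since $p_P=p_k$ in $R'$, it follows that $\pi_P$ divides $p_k-p$ in $R'$.

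In $R'$ the forms $\ell_1,\dots,\ell_{k-1}$ are nonzero, and forms from different groups are non-proportional. Thus the $\pi_P$ are pairwise coprime in $R'$, and their product divides $p_k-p$ there. This means that

$$p_k-p\equiv h\,\ell_1\cdots\ell_{k-1}\pmod{\ell_k}$$

for some $h\in R$. Then $p+h\,\ell_1\cdots\ell_{k-1}$ solves the system. ∎

## 3. A module with a triangular basis

Fix $N\ge1$ and order $W=\{1,\dots,N\}^n$ lexicographically. Permutations act on positions by $(w\sigma)_a=w_{\sigma(a)}$. For a pair $e=(a,b)$, let $s_e$ be the transposition of $a$ and $b$, and let $\ell_e=x_a-x_b$. Note that $ws_e<w$ if and only if $w_a>w_b$.

For a Dyck graph $G$, define the graded $R$-module

$$M_G=\{f:W\to R\ \mid\ f(v)\equiv f(vs_e)\ (\mathrm{mod}\ \ell_e)\ \text{ for all }v\in W,\ e\in G\}.$$

Each nontrivial congruence relates a word to a smaller word. Hence $f\in M_G$ if and only if, for every $v\in W$,

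$$f(v)\equiv f(vs_e)\pmod{\ell_e}\qquad\text{for all }e\in\operatorname{Inv}_G(v).\tag{3}$$

Call $f\in M_G$ a *$G$-generator at $w$* if

$$f(u)=0\ \text{ for all }u<w,\qquad f(w)=\prod_{e\in\operatorname{Inv}_G(w)}\ell_e.\tag{4}$$

**Lemma 2.** *For every $w\in W$ there is a $G$-generator at $w$. It can be chosen homogeneous of degree $|\operatorname{Inv}_G(w)|$ and supported on the rearrangements of $w$.*

*Proof.* Define $f$ on the words $\le w$ by (4). Then (3) holds for all $v\le w$. We define the remaining values in increasing order.

Let $v>w$. Suppose that $f$ is defined on the words smaller than $v$ and satisfies all the defining congruences between those words. We need a polynomial $p$, to serve as $f(v)$, such that

$$p\equiv f(vs_e)\pmod{\ell_e}\qquad\text{for all }e\in\operatorname{Inv}_G(v).$$

By Lemma 1 it suffices to take distinct $e,e'\in\operatorname{Inv}_G(v)$ and solve the congruences whose moduli lie in the plane $P$ spanned by $\ell_e$ and $\ell_{e'}$.

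*Case 1: $e$ and $e'$ are disjoint.* The only moduli in $P$ are $\ell_e$ and $\ell_{e'}$. The word $vs_es_{e'}=vs_{e'}s_e$ is smaller than $v$, and

$$p=f(vs_e)+f(vs_{e'})-f(vs_es_{e'})$$

solves both congruences.

In the remaining cases, $e$ and $e'$ involve three positions $a<b<c$. The pairs whose forms lie in $P$ are $(a,b)$, $(b,c)$ and $(a,c)$. At least two of them belong to $G$, so $(a,b),(b,c)\in G$ by (2).

*Case 2: of these three pairs, only $e$ and $e'$ lie in $\operatorname{Inv}_G(v)$.* Let $u$ be obtained from $v$ by sorting the letters in positions $a,b,c$ into weakly increasing order. Bubble sort takes each of $vs_e$ and $vs_{e'}$ to $u$ by the swaps $s_{(a,b)}$ and $s_{(b,c)}$. Each swap decreases the word, so all the words visited are smaller than $v$. Therefore

$$f(vs_e)\equiv f(u)\equiv f(vs_{e'})$$

modulo the ideal $(\ell_{(a,b)},\ell_{(b,c)})=(\ell_e,\ell_{e'})$. Write $f(vs_e)-f(vs_{e'})=g\ell_e-g'\ell_{e'}$ with $g,g'\in R$, and take

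$$p=f(vs_e)-g\ell_e=f(vs_{e'})-g'\ell_{e'}.$$

*Case 3: all three pairs lie in $\operatorname{Inv}_G(v)$.* Then $v_a>v_b>v_c$, so $v\sigma<v$ for each of the five permutations $\sigma\ne1$ of $\{a,b,c\}$. Take

$$p=-\sum_{\sigma\neq1}\operatorname{sgn}(\sigma)\,f(v\sigma).$$

Let $e''$ be any of the three pairs. The permutation $\sigma=s_{e''}$ contributes $f(vs_{e''})$. The other four permutations form two cosets $\{\sigma,\sigma s_{e''}\}$, and the two terms from each coset cancel modulo $\ell_{e''}$. So $p$ solves all three congruences.

This completes the construction of $f$. The defining congruences are homogeneous, and they only relate words that are rearrangements of one another. We may therefore replace $f$ by its component of degree $|\operatorname{Inv}_G(w)|$ and set it to zero outside the rearrangements of $w$. This preserves (4). ∎

**Lemma 3.** *If $f_w$ is a $G$-generator at $w$ for each $w\in W$, then $(f_w)_{w\in W}$ is an $R$-basis of $M_G$.*

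*Proof.* The $f_w$ are linearly independent by triangularity. Let $0\ne f\in M_G$, and let $w$ be the smallest word with $f(w)\ne0$. By (3), $f(w)$ is divisible by $\ell_e$ for every $e\in\operatorname{Inv}_G(w)$. Hence it is divisible by their product $f_w(w)$. Subtracting a multiple of $f_w$ makes $f$ vanish on all words $\le w$. Since $W$ is finite, repeating this step reduces $f$ to zero. ∎

## 4. Proof of Theorem B

**The group action.** Let $V=\mathbb C^N$ have standard basis $\xi_1,\dots,\xi_N$. Identify a function $f:W\to R$ with

$$\sum_{w\in W} f(w)\otimes\xi_{w_1}\otimes\cdots\otimes\xi_{w_n}\ \in\ R\otimes V^{\otimes n}.$$

For $e=(a,b)$, let $\tau_e$ be the $R$-linear map that exchanges the $a$-th and $b$-th copies of $V$. Then

$$M_G=\{f\ \mid\ f-\tau_ef\in\ell_e\,(R\otimes V^{\otimes n})\ \text{ for all }e\in G\}.$$

Let $GL(V)$ act diagonally on $V^{\otimes n}$ and trivially on $R$. This action is $R$-linear, preserves degree, and commutes with every $\tau_e$. So it preserves $M_G$ for every Dyck graph $G$, and it descends to the graded space

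$$\overline M=M_G/(x_1,\dots,x_n)M_G.$$

**A basis adapted to the corners.** For each $w\in W$, add to $G$ those corners in $C$ that are not inversions of $w$:

$$G_w=G\cup\bigl(C\setminus\operatorname{Inv}_C(w)\bigr).$$

This is a Dyck graph. Choose a $G_w$-generator $f_w$ at $w$ as in Lemma 2.

We have $M_{G_w}\subseteq M_G$ and $\operatorname{Inv}_{G_w}(w)=\operatorname{Inv}_G(w)$, so $f_w$ is also a $G$-generator at $w$. By Lemma 3, the images $\bar f_w$ form a $\mathbb C$-basis of $\overline M$. The vector $\bar f_w$ has degree $|\operatorname{Inv}_G(w)|$. Since $f_w$ is supported on rearrangements of $w$, the matrix $\operatorname{diag}(z_1,\dots,z_N)$ multiplies $\bar f_w$ by $z^w$.

**One subrepresentation for each corner.** For $e\in C$, let $U_e$ be the image in $\overline M$ of the submodule $M_{G+e}\subseteq M_G$. It is a graded subrepresentation. We claim that

$$U_e=\operatorname{span}\{\bar f_w\ :\ e\notin\operatorname{Inv}_C(w)\}.\tag{5}$$

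To see this, we exhibit a $(G+e)$-generator at each $w$.

- If $e\notin\operatorname{Inv}_C(w)$, then $G+e\subseteq G_w$. So $f_w$ lies in $M_{G+e}$, and it is a $(G+e)$-generator at $w$.
- If $e\in\operatorname{Inv}_C(w)$, then $\ell_ef_w$ lies in $M_{G+e}$, because it lies in $M_G$ and all its values are divisible by $\ell_e$. It is a $(G+e)$-generator at $w$.

By Lemma 3 these elements form an $R$-basis of $M_{G+e}$. Those of the second kind map to zero in $\overline M$, which proves (5).

**Conclusion.** Put

$$X=\bigcap_{e\in C\setminus S}U_e,\qquad Y=\sum_{e\in S}U_e,$$

where an empty intersection is $\overline M$ and an empty sum is $0$. By (5), all the $U_e$ are spanned by subsets of the same basis. Thus $X$ is spanned by the $\bar f_w$ with $\operatorname{Inv}_C(w)\subseteq S$, and $Y$ is spanned by the $\bar f_w$ with $S\not\subseteq\operatorname{Inv}_C(w)$.

The graded representation $X/(X\cap Y)$ therefore has a basis consisting of the images of the $\bar f_w$ with $\operatorname{Inv}_C(w)=S$. Its graded character is $L_{G,C,S}(z_1,\dots,z_N;q)$.

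The degree $k$ part of this representation is a subquotient of $R_k\otimes V^{\otimes n}$, which is a finite direct sum of copies of $V^{\otimes n}$. By Schur's theorem, $L_{G,C,S}(z_1,\dots,z_N;q)$ is an $\mathbb N[q]$-combination of Schur polynomials of degree $n$.

This holds for every $N$, so $L_{G,C,S}$ is symmetric. For $N\ge n$ the Schur polynomials of degree $n$ are linearly independent, so the coefficients just obtained are the Schur coefficients of $L_{G,C,S}$. ∎

*Example.* Take $n=2$, $G=\varnothing$ and $C=\{e\}$ with $e=(1,2)$. Then $\overline M=V\otimes V$ and

$$M_{G+e}=\bigl(R\otimes\operatorname{Sym}^2V\bigr)\oplus\bigl((x_1-x_2)R\otimes\Lambda^2V\bigr).$$

So $U_e=\operatorname{Sym}^2V$ accounts for the words with $w_1\le w_2$, and $\overline M/U_e\cong\Lambda^2V$ accounts for those with $w_1>w_2$.

## 5. Proof of Theorem A

For real numbers $r_1<\dots<r_n$, consider the sets of pairs

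$$G=\{(a,b): r_b-r_a<m\},\qquad C=\{(a,b): r_b-r_a=m\}.\tag{6}$$

If $a<b<c$ and $r_c-r_a\le m$, then $(a,b),(b,c)\in G$. So $G$ is a Dyck graph and $C$ is a set of corners of $G$.

Choose $\varepsilon>0$ with $\varepsilon\lambda_1<1$, and put $r(i,j)=\varepsilon j-d(i,j)$. On the cells of the strip, $r$ increases strictly along the reading order. Number the cells $1,\dots,n$ in that order, let $r_1<\dots<r_n$ be their values, and define $G$ and $C$ by (6). A filling $T$ is now a word $w$, and $z^T=z^w$. For cells $\alpha=(i,j)$ and $\beta=(i',j')$,

$$r(\alpha)-r(\beta)=d(\beta)-d(\alpha)+\varepsilon(j-j'),\qquad|\varepsilon(j-j')|<1.\tag{7}$$

**The column condition.** The difference (7) is an integer exactly when $j=j'$, and it then equals $m(i'-i)$. So no pair in $G$ lies within one column, and $(a,b)\in C$ exactly when cell $a$ is directly above cell $b$. Hence $T$ is semistandard if and only if $\operatorname{Inv}_C(w)=C$.

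**The statistic.** By (7), the first two lines of (1) can both be written as

$$\max\bigl(0,\;m-\bigl|\lfloor r(\alpha)-r(\beta)\rfloor\bigr|\bigr).$$

Let $a<b$ be cells in different columns, and put $k=\lfloor r_b-r_a\rfloor\ge0$. Then $\lfloor r_a-r_b\rfloor=-k-1$.

- If $w_a>w_b$, then $\alpha$ is cell $b$, and the pair contributes $\max(0,m-k)$.
- If $w_a\le w_b$, then $\alpha$ is cell $a$, and the pair contributes $\max(0,m-k-1)$.

The first amount exceeds the second by $1$ when $k<m$, that is, when $(a,b)\in G$. Otherwise both amounts are zero. Summing over all pairs gives

$$\operatorname{dinv}_m(T)=\kappa+|\operatorname{Inv}_G(w)|,$$

where $\kappa\ge0$ is the sum of the second amounts and does not depend on $T$.

Therefore $D_n^{(m),\lambda}=q^\kappa L_{G,C,C}$, and Theorem A follows from Theorem B. ∎

## 6. Ribbons and Macdonald positivity

Theorem B also gives Schur positivity of the LLT polynomial of any $k$-tuple of ribbons, in the inversion model of [HHLRU, §5.2]. Take $m=1$ in (6), and let $r$ be the adjusted content divided by $k$. Then $\operatorname{Inv}_G$ is the set of LLT inversions, and $C$ consists of the pairs of adjacent cells within a ribbon. A filling is semistandard exactly when $\operatorname{Inv}_C$ is the set of vertically adjacent pairs.

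Haglund, Haiman and Loehr observed that positivity for ribbons implies Macdonald positivity, which Haiman first proved using Hilbert schemes [H1]. We spell out the deduction, which needs one further published result.

Read the cells of the French diagram of $\mu$ row by row, from top to bottom and from left to right. Two cells *attack* if they lie in the same row, or in consecutive rows with the upper cell strictly to the right of the lower one. Let $G$ be the set of attacking pairs and $C$ the set of vertically adjacent pairs. For $S\subseteq C$, let $a(S)$ be the sum of $\operatorname{arm}(\alpha)$, and $\operatorname{maj}(S)$ the sum of $\operatorname{leg}(\alpha)+1$, over the upper cells $\alpha$ of the pairs in $S$.

In this notation, the formula [HHL, Theorem 2.2] for the modified Macdonald polynomial reads

$$\widetilde H_\mu(z;q,t)=\sum_{S\subseteq C}q^{-a(S)}\,t^{\operatorname{maj}(S)}\,L_{G,C,S}(z;q),$$

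and no negative power of $q$ occurs when the summands are expanded [HHL, §2].

**Corollary.** *$\widetilde H_\mu(z;q,t)$ is Schur positive.*

*Proof.* The sets $G$ and $C$ have the form (6) with $m=1$ and $r(i,j)=\varepsilon j-i$, where $0<\varepsilon<1/\mu_1$. Apply Theorem B to each summand. ∎

Our argument does not give a combinatorial rule for the Schur coefficients. It also does not treat LLT polynomials whose shapes contain a $2\times2$ square, which are covered by [GH]. Neither is part of Theorem A.
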